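\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\V}{\mathbb V}
\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\cM}{\mathcal M}\newcommand{\cC}{\mathcal C}
\newcommand{\fL}{\mathfrak L}\newcommand{\fJ}{\mathfrak J}\newcommand{\fp}{\mathfrak p}
\newcommand{\bG}{\mathbf G}\newcommand{\bS}{\mathbf S}\newcommand{\bR}{\mathbf R}
\newcommand{\tA}{\widetilde A_4}\newcommand{\tL}{\widetilde L}\newcommand{\tP}{\widetilde\Pi}
\newcommand{\Gs}{G^{\#}_{\emptyset}}
\DeclareMathOperator{\Sur}{Sur}\DeclareMathOperator{\Ht}{Ht}\DeclareMathOperator{\Tr}{Tr}
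\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\disc}{disc}\DeclareMathOperator{\cont}{cont}\DeclareMathOperator{\adj}{adj}

\title{A non-abelian Cohen--Lenstra moment for cyclic cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a cyclic cubic number field has on average $1/12$ unramified quaternion extensions with Galois group $\mathrm{SL}_2(\mathbb F_3)$ over $\Q$. This is the case $\Gamma=\Z/3\Z$, $H=Q_8$ of Liu's non-abelian Cohen--Lenstra conjecture with roots of unity. We also prove that the lifting invariant of unramified $(\Z/2\Z)^2$-extensions is equidistributed, so that half of them extend to quaternion extensions. We parametrize the extensions by Lagrangian lattices, and count these by unipotent dynamics on a flag variety of $G_2$.
\end{abstract}

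\maketitle

\section{Introduction}

The heuristics of Cohen, Lenstra and Martinet \cite{CL,CM} describe the class group of a random Galois extension with a given group $\Gamma$. Malle \cite{Malle} found numerically that they need a correction at primes dividing the number of roots of unity in the base field. Over $\Q$ the only such prime is $2$, and the first family in which it is prime to $|\Gamma|$ is that of cyclic cubic fields.

Liu \cite{Liu}, extending \cite{LWZB}, proposed a non-abelian form of the corrected heuristics. Let $\Gs(K)$ be the Galois group of the maximal extension of $K$ that is unramified at all places and has degree prime to $|\Gamma|$. Let $H$ be a finite $\Gamma$-group of order prime to $|\Gamma|$ with trivial coinvariants. For totally real $\Gamma$-extensions $K/\Q$, \cite[Conjecture 1.2]{Liu} says that the average of $\#\Sur_\Gamma(\Gs(K),H)$ is
\begin{equation}\label{eq:Liu}
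\frac{\#H_2(H\rtimes\Gamma,\Z)_{(|\Gamma|)'}[2]}{[H:H^\Gamma]}.
\end{equation}
The numerator counts the values of a lifting invariant, and each value should contribute $1/[H:H^\Gamma]$. The theorems behind this prediction concern function fields.

In this paper we prove the prediction over $\Q$ for $\Gamma=\Z/3\Z$ and the quaternion group $H=Q_8$. We also prove the equidistribution of the corresponding lifting invariant.

\subsection{Main results}

From now on $\Gamma=\Z/3\Z$. It acts nontrivially on $V_4=(\Z/2\Z)^2$ and on $Q_8$, with $V_4\rtimes\Gamma=A_4$ and $Q_8\rtimes\Gamma=\tA:=\mathrm{SL}_2(\mathbb F_3)$. Let $E(X)$ be the set of cyclic cubic fields, with an identification of the Galois group with $\Gamma$, whose ramified primes have product at most $X$.

\begin{theorem}\label{thm:Q8}
We have
\[
\lim_{X\to\infty}\frac1{\#E(X)}\sum_{K\in E(X)}\#\Sur_\Gamma(\Gs(K),Q_8)=\frac14 .
\]
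\end{theorem}

This agrees with \eqref{eq:Liu}, because $H_2(\tA,\Z)=0$ and $[Q_8:Q_8^\Gamma]=4$. Each extension is given by three surjections, whence the average $1/12$ in the abstract.

An element $\sigma\in\Sur_\Gamma(\Gs(K),V_4)$ gives a surjection $G_\Q\to A_4$. It has a unique lift $\rho:G_\Q\to\tA$ whose inertia groups at all primes have odd order (\S\ref{ss:proofs}). The image of complex conjugation under $\rho$ is the \emph{lifting invariant}
\[
\omega(\sigma)\in\{\pm1\}=H_2(A_4,\Z).
\]
It equals $1$ exactly when $\sigma$ lifts to an element of $\Sur_\Gamma(\Gs(K),Q_8)$.

\begin{theorem}\label{thm:omega}
For each $\delta\in\{\pm1\}$,
\[
\lim_{X\to\infty}\frac1{\#E(X)}\sum_{K\in E(X)}\#\{\sigma\in\Sur_\Gamma(\Gs(K),V_4)\mid\omega(\sigma)=\delta\}=\frac14 .
\]
\end{theorem}

This is the number field analogue of \cite[Theorem 1.1]{Liu} for this group. It proves the conjecture, discussed by Boston and Bush \cite{BB}, that half of these $V_4$-extensions extend to unramified $Q_8$-extensions. The sum over $\delta$ is the abelian moment predicted by Malle.

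Both theorems follow from a count with local conditions. For a finite set $S\ni2,3$ of primes, let $c_S$ be the residue at $s=1$ of $\prod(1+2p^{-s})$, the product being over $p\notin S$ with $p\equiv1\bmod3$.

\begin{theorem}\label{thm:count}
For $p\in S$ let $\Sigma_p$ be a nonempty conjugation-invariant set of homomorphisms $G_{\Q_p}\to\tA$, with inertia of odd order if $p>3$. Consider the totally real surjections $\rho:G_\Q\to\tA$ that restrict into $\Sigma_p$ for $p\in S$ and have inertia of odd order outside $S$. The number of those whose ramified primes outside $S$ have product at most $X$ is asymptotic to
\[
c_SX\prod_{p\in S}\frac{\#\Sigma_p}{24}.
\]
\end{theorem}

The idea of the proof is as follows. The $\rho$ correspond to Lagrangian sublattices $L$ of $\Z[\zeta_3]^3$ on which a pencil of $3$-forms vanishes. We count pairs consisting of $L$ and a plane $\Pi\subset L$ of nearly minimal covolume. The plane singles out a member $\lambda$ of the pencil, and the planes belonging to a given $\lambda$ form a flag variety of $G_2$. Those of the relevant height are spread over about $|\lambda|^4$ octonion lattices, with $O(1)$ expected in each. So they cannot be counted one lattice at a time. However, the lattices come in closed orbits of $\SO_3$, and these orbits equidistribute.

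\subsection{Prior works and further questions}

Lifting invariants entered this subject through the work of Ellenberg--Venkatesh--Westerland and of Wood \cite{Wood19}. Sawin and Wood \cite{SW} refine Liu's invariant to a class in $H_3$, determine the predicted distribution, and prove the moments over $\mathbb F_q(t)$ for $q$ large in terms of $\Gamma$ and $H$; see also \cite{LL}. For number fields they prove that groups of predicted probability zero do not occur.

Non-abelian moments over $\Q$ were computed by Bhargava \cite{Bh14} and Alberts--Klys \cite{AK}, for quadratic fields and groups of even order, which lie outside \eqref{eq:Liu}. We know of no other proven case of Liu's number field conjecture in which $H$ is non-abelian and its order shares a factor with the number of roots of unity. Bhargava \cite{Bh05} found the average $2$-torsion in the class groups of all cubic fields, among which the cyclic ones have density zero.

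The geometry in Section~\ref{s:Lag} is that of linear sections of the Lagrangian Grassmannian, studied by Iliev and Ranestad \cite{IR}. The link between a hyperplane section and the adjoint variety of $G_2$ is known to algebraic geometers; see \cite{Kuz}. The equidistribution theorem that we use is due to Gorodnik and Oh \cite{GO}, and rests on the work of Ratner and Mozes--Shah. Its use for a definite form follows Ellenberg--Venkatesh \cite{EV}, and its combination with an integrability estimate follows Eskin--Margulis--Mozes \cite{EMM}. Lemma~\ref{lem:Shiu} adapts the method of Erd\H os and Shiu \cite{Shiu}.

Our proof gives no error term. It also says nothing about the class in $H_3$ beyond $\omega$, or about $H$ with larger abelianization. In particular it does not determine the distribution of the $2$-class tower group.

\subsection{Outline of the paper}

Section~\ref{s:Lag} gives the parametrization, and Section~\ref{s:G2} passes to $G_2$. Section~\ref{s:upper} proves the upper bounds that control the cusp and the sieve. Section~\ref{s:asymp} proves the asymptotic formulas.

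\subsection{Notation}

Let $\zeta$ be a primitive cube root of unity, $F=\Q(\zeta)$ and $\cO=\Z[\zeta]$, with norm $\Nm$ and trace $\Tr$. The content $\cont$ of a lattice vector is the largest rational integer dividing it, and the vector is \emph{primitive} if its content is $1$. The letter $\lambda$ always denotes a primitive element of $\cO$. We write $x\approx U$ for $U\le|x|<2U$, and $\tau$ for the divisor function. The letters $\kappa$ and $\theta$ denote large and small positive absolute constants that may change from line to line, and $\varepsilon>0$ is arbitrary.

\section{Lagrangian lattices}\label{s:Lag}

\subsection{The parametrization}

Regard $W=F^3$ as a $\Q$-space with lattice $\Lambda=\cO^3$, and write $z=a-\zeta b$ with $a,b\in\Q^3$. The dot product is $F$-bilinear, and $|z|^2=z\cdot\bar z$. The height $\Ht$ of a subspace is the covolume of its intersection with $\Lambda$. Put
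\begin{gather*}
\langle z,z'\rangle=a\cdot b'-a'\cdot b=(z\cdot\bar z'-\bar z\cdot z')/(\zeta-\bar\zeta),\\
e(z,z',z'')=\det(\bar z,z',z'')+\det(z,\bar z',z'')+\det(z,z',\bar z''),\qquad e_\mu=-\tfrac13\Tr(\zeta\mu e)\quad(\mu\in F).
\end{gather*}
Polarizing the identity $\Nm(\gamma)\Tr(-\zeta\gamma)=s^3-t^3$ for $\gamma=s-\zeta t$ gives $e_1=\det(a,a',a'')-\det(b,b',b'')$. Also
\begin{equation}\label{eq:mu}
\langle\mu z,\mu z'\rangle=\Nm(\mu)\langle z,z'\rangle,\qquad e_1(\mu z,\mu z',\mu z'')=\Nm(\mu)\,e_\mu(z,z',z'').
\end{equation}
Hence $e_1$ and $e_\zeta$, and so all $e_\mu$ with $\mu\in\cO$, are integral on $\Lambda$.

Let $\tL=z_1\wedge z_2\wedge z_3$ span a Lagrangian subspace $L$. Let $Z$ be the matrix with columns $z_i$, and put $\pi=\det Z$. If $\tL$ is primitive, then $|\pi|=\Ht(L)$. Let $\cX$ be the $\Q$-variety of such $\tL$ with $e(\tL)=0$ and $\Nm(\pi)\ne0$.

The matrix $M=Z\bar Z^{-1}$ is symmetric, $M\bar M=1$, and $L=\{z: z=M\bar z\}$. Since $e(\tL)=\pi\tr\bar M$, we get
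\[
\cX=\{(M,\pi): M=M^{t},\ M\bar M=1,\ \tr M=0,\ \det M=\pi/\bar\pi\}.
\]
Both $M$ and $M^{-1}$ have trace zero, so the eigenvalues of $M$ are the three cube roots of $\pi/\bar\pi$.

Let $\bR=\mathrm{Res}_{F/\Q}\mathbb G_m$. The group $\SO_3\times\bR$ acts on $\cX$ by $\Nm(t)^{-1}\bigwedge^3(th)$, that is,
\[
(h,t)(M,\pi)=\big((t/\bar t)\,hMh^{-1},\ (t^2/\bar t)\,\pi\big).
\]
This action is geometrically transitive. The point $\tL_0$ with $Z=\mathrm{diag}(1,\zeta^2,\zeta)$ has as stabilizer the constant group $A_4$ of signed cyclic permutation matrices of determinant $1$, each with a suitable $t\in\mu_3(F)$.

Let $\bG$ be the group of pairs $(q,t)$, where $q$ is a Hamilton quaternion of reduced norm $\Nm(t)$. Conjugation on pure quaternions makes it a double cover of $\SO_3\times\bR$. It is a split extension of $\bR$ by the group $\bS$ of quaternions of norm one. The stabilizer of $\tL_0$ in $\bG$ is the group $\tA$ of Hurwitz units.

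We have $H^1(\Q_p,\bG)=1$, while $H^1(\Q,\bG)=H^1(\R,\bS)$ has two elements, the nontrivial one represented by $-1$. Therefore:
\begin{itemize}
\item the $\bG(\Q_p)$-orbits on $\cX(\Q_p)$ correspond to conjugacy classes of homomorphisms $G_{\Q_p}\to\tA$;
\item the $\bG(\Q)$-orbits on $\cX(\Q)$ correspond to conjugacy classes of totally real $\rho:G_\Q\to\tA$.
\end{itemize}
Stabilizers are centralizers of images. We call $\tL$ \emph{surjective} if its $\rho$ is.

\subsection{Integral points}

Let $p>3$. We call $\tL\in\cX(\Q_p)$ \emph{good} if it is integral and $v_p(\Nm\pi)\le1$. Pass to an unramified extension that splits $F$, and use the coordinates $(z,\bar z)$. After exchanging the two if necessary, a good point has $\bar\pi$ a unit, and its lattice is
\begin{equation}\label{eq:graph}
\{(Ms,s)\},\qquad M\text{ integral},\quad M^3=\pi/\bar\pi .
\end{equation}
If $v_p(\Nm\pi)=1$, then $p$ splits and $\Z_p[M]$ is a discrete valuation ring. In that case $\Z_p^3\simeq\Z_p[M]$, and $s\cdot s'$ is the coefficient of $M^2$ in $\alpha ss'$ for a unit $\alpha$, which we may take in $\Z_p$.

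\begin{lemma}\label{lem:good}
The orbit of $\tL\in\cX(\Q_p)$ contains a good point if and only if its inertia group has odd order. In that case the $g\in\bG(\Q_p)$ with $g\tL$ good form one coset of $\bG(\Z_p)$. The good points have $v_p(\Nm\pi)=1$ exactly when the orbit is ramified.
\end{lemma}

\begin{proof}
The orbit map of $\tL_0$ is finite \'etale over $\Z_p$. With Lang's theorem, this shows that the points with $\Nm\pi$ a unit give exactly the unramified classes, each through one coset.

Let $p$ split. The matrix $M$ of $\tL_0$ permutes $(1,1,1)$, $\ell=(1,\zeta,\zeta^2)$ and $\ell'=(1,\zeta^2,\zeta)$ cyclically. Take the cocharacter $q=\mathrm{diag}(s,s^2)$, $t=(s^2,s)$ of $\bG$ that scales $\ell,\ell'$ by $s^{-1},s$. At $s=p^{1/3}$ it moves $\tL_0$ to a good $\Q_p$-point with $(\pi,\bar\pi)=(p,1)$ and inertia of order $3$. Exchanging $z$ and $\bar z$ gives the other class of inertia generators.

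By the description after \eqref{eq:graph}, every good point with $v_p(\Nm\pi)=1$ is equivalent to one of these two under $\bG(\Z_p^{\rm nr})$. Conversely, every class with inertia of order $3$ is an unramified twist of one of them by the centralizer $\Z/6\Z$. That centralizer is integral, so Lang's theorem gives a good point.

Finally, suppose that $\tL$ and $(h,t)\tL$ are both good and ramified. The valuations of $t^2/\bar t$ force $t$ to be a unit. Then $h$ is integral, because there is only one self-dual $\Z_p[M]$-lattice.
\end{proof}

\begin{lemma}\label{lem:bad}
Let $\tL\in\cX(\Q_p)$. Modulo $(\SO_3\times\bR)(\Z_p)$, the number of $g\in(\SO_3\times\bR)(\Q_p)$ for which $g\tL$ is integral with $v_p(\Nm\pi)=j$ is at most $2(j+1)(p+2)^{j/2}$. It is $O(1)$ for $j\le3$.
\end{lemma}

\begin{proof}
There are at most $j+1$ choices of $t$; fix one. If $\tL$ is integral, so are $\bar Z\adj Z=\pi\bar M$ and its conjugate. One of these, say $M'$, has determinant of valuation at most $3j/2$ at a given place above $p$.

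The self-dual lattices in $\Q_p^3$ are the vertices of a tree, and the neighbours of a vertex correspond to isotropic lines $\ell$ modulo $p$. The vertices at which $M'$ is integral form a subtree, with $n(M')$ vertices say. If the neighbour $\ell$ belongs to it, then $\ell$ is an eigenline modulo $p$ and $\ell\cdot M'\ell\equiv0\bmod p^2$.

If $M'\not\equiv0\bmod p$, its reduction is nilpotent or has distinct eigenvalues, and it has at most one isotropic eigenline. So $n(M')\le\max(2,(p+2)\,n(M'/p))$, which gives the first bound. If $p\,\|\,M'$, the admissible $\ell$ lie on two distinct conics, so $p+2$ can be replaced by $5$. This gives the second bound.
\end{proof}

\subsection{Vectors and planes}

For $v=a-\zeta b$, let $A(v)$ be the $2\times2$ Gram matrix of $a,b$. Let $Q_v(\mu)$ be the value of $-a\cdot b$ at $\mu v$. Then
\begin{equation}\label{eq:Q}
3Q_v(\mu)=\Nm(\mu)|v|^2+\Tr(\zeta^2\mu^2\,v\cdot v).
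\end{equation}
The data $A(v)$, $Q_v$ and $(|v|^2,v\cdot v)$ determine each other linearly over $\Z[1/6]$. Up to constant factors, $\det A(v)$ is $|v|^4-\Nm(v\cdot v)$ and $\disc Q_v$ is $|v|^4-4\Nm(v\cdot v)$.

Define self-adjoint operators $J_\mu$ on $v^\perp/v$ by $\langle J_\mu y,y'\rangle=e_\mu(v,y,y')$. We have $J_1(a',b')=(-b\times b',-a\times a')$. From this and \eqref{eq:mu}, $\tr J_\mu=0$ and $J_\mu^2=Q_v(\mu)$.

\begin{lemma}\label{lem:scalar}
Over a field of characteristic not $2$ or $3$, suppose $Q_v\ne0$. Then there is no plane in $v^\perp/v$ on which all $J_\mu$ act as scalars.
\end{lemma}

\begin{proof}
Suppose $J_\mu$ acts on a plane $K$ as $r(\mu)$, so that $r^2=Q_v$. Choose $\mu_1$ with $r(\mu_1)\ne0$ and $\mu_0\ne0$ with $r(\mu_0)=0$. The eigenspaces of $J_{\mu_1}$ are $K$ and $K^\perp$. The operator $J_{\mu_0}$ kills $K$, has image in $K^\perp$, and anticommutes with $J_{\mu_1}$. Hence it is zero.

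If $\Nm(\mu_0)\ne0$, then \eqref{eq:mu} reduces us to $\mu_0=1$, and the formula for $J_1$ gives a contradiction. Otherwise we may assume that $e_{\mu_0}=e$ in the coordinates $(z,\bar z)$. Write $v=(s,t)$. Up to a constant, $J_{\mu_0}(0,t')=(0,s\times t')$ for $t'\perp s$, so $s=0$. Then $J_{\mu_0}(s',0)=(0,t\times s')$ for $s'\perp t$, so $t\cdot t=0$. Thus $Q_v=0$.
\end{proof}

Let $\tL\in\cX$, and let $\tP\in\bigwedge^2L$ span a plane $\Pi$. Write $\tL=\tP\wedge w_0$. Since $e(\tL)=0$, there is a unique $u=u(\tL,\tP)\in F$ with
\begin{equation}\label{eq:u}
e_\mu(\tP\wedge w)=[u,\mu]\,\langle w_0,w\rangle\qquad(\mu\in F,\ w\in\Pi^\perp),
\end{equation}
where $[\ ,\ ]$ is a unimodular alternating form on $\cO$. It has degree $2$ in $\tP$ and degree $-1$ in $\tL$. If $u\neq0$, then $\Pi$ determines $L$. If $\tL$ and $\tP$ are primitive, then $u\in\cO$ and $|u|\ll\Ht(\Pi)^2/\Ht(L)$. For $\tP=v\wedge y$, equation \eqref{eq:u} says that
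\begin{equation}\label{eq:quad}
v\wedge y\wedge J_\mu y=[u,\mu]\,\tL .
\end{equation}
So if an integer $g$ divides $u$, then $y$ is a common eigenvector of the $J_\mu$ modulo $g$, and $g\mid\disc Q_v$.

\begin{lemma}\label{lem:local}
Let $\tL$ be good at $p$.
\begin{enumerate}
\item For primitive $v\in L$ we have $p^2\nmid A(v)$. The $v$ with $p\mid A(v)$ lie on one line modulo $p$.
\item The primitive $\tP$ with $p^k\mid u$ lie in at most four classes in $\mathbb P^2(\Z/p^k\Z)$.
\item Let $\fp\mid p$ be split, and let $\chi_\fp(v)$ be the quadratic character of $-v\cdot v$ modulo $\fp$. Its mean on $L$ is $1+O(1/p)$ if $\fp\mid\pi$, and $O(1/p)$ otherwise.
\end{enumerate}
If $\tL\in\cX(\Q)$ is surjective, then $u$, $\det A(v)$ and $\disc Q_v$ are nonzero for all nonzero rational $\tP\in\bigwedge^2L$ and $v\in L$.
\end{lemma}

\begin{proof}
Use \eqref{eq:graph}. The entries of $A(v)$ generate the same ideal as the $s\cdot M^is$ for $0\le i\le2$. In the unramified case this is the unit ideal, by Vandermonde's determinant. In the ramified case it is the unit ideal unless $M^2\mid s$, and then it is $(p)$. This proves (1).

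Write $\Pi=\{x\cdot s=0\}$. The nearby Lagrangians containing $\Pi$ are the graphs of $M+\epsilon xx^t$. Differentiating $\tr M$ and $\tr\adj M$ identifies $u$ with $(x\cdot x,\,x\cdot Mx)$. In the unramified case these conics meet transversally. In the ramified case they are $2x_1x_3+x_2^2$ and $2x_2x_3+(\det M)x_1^2$. They have a simple common zero, and a triple one that does not lift modulo $p^2$. This proves (2).

If $\fp\nmid\pi$, then $v\cdot v$ is a nondegenerate ternary form modulo $\fp$. If $\fp\mid\pi$, then $Ms$ runs over $\ell^\perp$ for an isotropic line $\ell$, and the form on $\ell^\perp/\ell$ is $-x^2$. This proves (3).

For the last claim, identify $L$ with $L_0$ over $\overline\Q$ by an element of $\bG$. The Galois conjugates of the coordinates $x$ of a rational vector are then its translates under $A_4$. The zeros of $u$ are the four points $(1:\pm1:\pm1)$, and $\disc Q_v$ is proportional to $\prod(x_1\pm x_2\pm x_3)$. Over $\R$, $\det A(v)$ is proportional to $\sum_{i<j}x_i^2x_j^2$, which vanishes only on the axes. In each case vanishing would contradict the irreducibility of the representation of $A_4$.
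\end{proof}

\section{Null planes in the split octonions}\label{s:G2}

\subsection{The flag variety}

Let $\V=W\oplus\Q$, with lattice $\V_\Z=\Lambda\oplus\Z$ and quadratic form $a\cdot b+m^2$. We identify $x=(a,b,m)$ with the Zorn matrix $\left(\begin{smallmatrix}m&a\\ b&-m\end{smallmatrix}\right)$, a split octonion of trace zero. Then $xx'=0$ means
\begin{equation}\label{eq:null}
b\times b'=ma'-m'a,\qquad a\times a'=mb'-m'b,\qquad a\cdot b'=a'\cdot b=-mm'.
\end{equation}
A plane is \emph{null} if the product vanishes on it.

We use the following standard facts about the automorphism group $G_2$; see \cite{SV} for the octonions. For isotropic $x\ne0$, the space $\V_x=\{x':xx'=0\}$ is isotropic of dimension $3$, and its Pl\"ucker vector is quadratic in $x$. The null planes through $x$ are the planes between $x$ and $\V_x$. The group $G_2(\Z_p)$ is transitive on pairs consisting of a primitive isotropic vector and a null plane through it.

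The nonzero Pl\"ucker vectors of null planes form a variety $\cY=G_2/(\mathrm{SL}_2\ltimes\text{unipotent})$, with $\#\cY(\mathbb F_p)=p^6-1$. Its invariant volume form $\omega_\cY$ is homogeneous of degree $3$. The group $\SO_3$ embeds in $G_2$ by acting on $a$ and $b$.

\begin{lemma}\label{lem:null}
Projection to $W$ identifies the null planes with the isotropic planes $\Pi$ such that $e_1(\tP\wedge\Pi^\perp)=0$.
\end{lemma}

\begin{proof}
Let $z,z'$ be a basis of $\Pi$. The condition says that the vector $(-b\times b',-a\times a')$ lies in $\Pi$. Equivalently, it equals $m(z')z-m(z)z'$ for a linear form $m$ on $\Pi$. These are the first two equations of \eqref{eq:null}. The identity $J_1^2=-a\cdot b$ then gives $m^2=-a\cdot b$ on $\Pi$. Polarization and isotropy give the third equation.
\end{proof}

By \eqref{eq:mu} and \eqref{eq:u}, if $u\ne0$ is a rational multiple of $\lambda$, then $\lambda\Pi$ is a null plane.

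\subsection{The lattices attached to $\lambda$}

Let $p>3$ and $p^k\,\|\,\Nm(\lambda)$ with $k\ge1$. The image of $\lambda\Lambda\oplus\Z$ in $\V_\Z/p^k$ is $E=\{a\equiv\nu b\}$, for a primitive cube root of unity $\nu$. It is nondegenerate of rank $4$.

Send $(\nu b,b,m)\in E$ to the quaternion $\xi=\nu m+b\in M_2(\Z/p^k\Z)$. Then \eqref{eq:null} becomes $\bar\xi\xi'=0$. So the null planes in $E$ form one ruling, indexed by $\mathbb P^1(\Z/p^k\Z)$, and each primitive isotropic vector of $E$ lies in exactly one of them.

Let $\fJ_{\lambda,p}$ be the set of lattices
\[
\fL=\Pi_0+p^k\Pi_0^\perp+p^{2k}\V_{\Z_p},
\]
where $\Pi_0$ is a null direct summand of $\V_{\Z_p}$ whose reduction $\overline\Pi_0$ lies in $E$. Each is $p^k$ times a $G_2(\Q_p)$-translate of $\V_{\Z_p}$. Those with a given $\overline\Pi_0$ are the graphs of $p^k$ times the skew maps $\Pi_0\to\V_{\Z_p}/\Pi_0^\perp$, all of which are realized by a long root group. They are thus indexed by $j\in\Z/p^k\Z$, and
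\begin{equation}\label{eq:J}
\#\fJ_{\lambda,p}=p^{2k}(1+1/p).
\end{equation}

\begin{lemma}\label{lem:mult}
Let $y\in\V_{\Z_p}$ be primitive and isotropic.
\begin{enumerate}
\item If $y\in\lambda\Lambda\oplus\Z$, then $y$ lies in exactly one $\fL\in\fJ_{\lambda,p}$, and $\V_y\cap\fL=\V_y\cap(\lambda\Lambda\oplus\Z)$ at $p$.
\item The vector $p^iy$ is primitive in at most $2p^{i+t}$ lattices of $\fJ_{\lambda,p}$, and in none if $i>2k$. Here $t=0$ if $i<k$, and $p^t=\gcd(p^k,\cont A(y))$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The vector $y$ determines $\overline\Pi_0$ and then $j$, and we may lift $\overline\Pi_0$ to a plane $\Pi_0\ni y$. Since $\V_y\subset\Pi_0^\perp$, and $E$ has no isotropic $3$-space modulo $p$, both intersections equal $\Pi_0+p^k(\V_y\cap\V_{\Z_p})$.

(2) If $i<k$, then $y$ determines $\overline\Pi_0$ modulo $p^{k-i}$, and $p^iy$ determines $j$ modulo $p^{k-i}$. For every $i$, the vector $y$ is orthogonal to $\Pi_0$ modulo $p^{n}$, where $n=\min(k,2k-i)$. So its orthogonal projection $\xi$ to $E$ lies in $\overline\Pi_0$ modulo $p^n$. If $\xi$ has content $p^{t'}$, this leaves at most $2p^{k-n+t'}$ planes, each with at most $p^{\min(i,k)}$ values of $j$. We have $t'=0$ for $i<k$. In general $a\equiv-\nu b$ and $m\equiv0$ modulo $p^{t'}$, so $p^{t'}\mid A(y)$ because $y$ is isotropic.
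\end{proof}

Let $N$ be the prime-to-$3$ part of $\Nm(\lambda)$. Let $\fJ_\lambda$ be the set of lattices in $\V$ that belong to $\fJ_{\lambda,p}$ for $p\mid N$ and agree with $\V_\Z$ elsewhere. For $\fL\in\fJ_\lambda$, let $\Ht_\fL$ be the height of subspaces with respect to $N^{-1}\fL$. For a primitive $x\in\fL$ we thus have $\Ht_\fL(x)=|x|/N$, and we write $c(x)$ for its content in $\V_\Z$.

Suppose that $\tL$ is good at all $p>3$, and that $\Pi\subset L$ has $u\in\Q^\times\lambda$. By \eqref{eq:graph}, the vectors of $L$ divisible by a given prime of $\cO$ span at most a line modulo $p$. So Lemma~\ref{lem:mult}(1) applies to some vector of $\lambda\Pi$ at each $p\mid N$. Hence there is a unique $\fL\in\fJ_\lambda$ whose intersection with $\lambda\Pi$ is $\lambda(\Pi\cap\Lambda)$ away from $3$, and
\begin{equation}\label{eq:height}
\Ht_\fL(\lambda\Pi)\asymp\Ht(\Pi)/|\lambda|^2 .
\end{equation}

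\subsection{Volume forms}

Let $\omega_\cX$ be $\Nm(\pi)$ times the form that pulls back to an invariant gauge form of $\bG$ over $\Z[1/6]$. It is homogeneous of degree $2$. Let $\cM$ be the variety of pairs $(\tL,\tP)$ with $\Nm(u)\ne0$. Give it the form $\omega_\cX\wedge d\tP$, where $d\tP$ is the volume form on $\bigwedge^2L$ defined by $\tL$.

\begin{lemma}\label{lem:form}
The map $(\tL,\tP)\mapsto(u,\bigwedge^2(u)\tP)$ is an open immersion $\cM\to\bR\times\cY$. It carries $\omega_\cX\wedge d\tP$ to a constant rational multiple of $\Nm(u)^{-4}du\wedge\omega_\cY$.
\end{lemma}

\begin{proof}
By \eqref{eq:u}, the pair $(u,\tP)$ determines $w_0$ modulo $\Pi$. So the map is injective, and both varieties are smooth of dimension $8$. The ratio of the two forms is a unit on $\cM$. The units of $\cX$ come from characters of $\bG$, and $u=0$, $\bar u=0$ are irreducible divisors. So the ratio is a constant times $\Nm(\pi)^i\Nm(u)^j$. Both forms have degree $3$ under scaling of $\tP$ and degree $0$ under scaling of $\tL$. Hence $i=j=0$.
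\end{proof}

The unramified classes of homomorphisms $G_{\Q_p}\to\tA$ have total mass $1$, each weighted by the inverse order of its centralizer. Those with inertia of order $3$ have mass $n_p$, where $n_p=2$ if $p\equiv1\bmod3$ and $n_p=0$ otherwise. By Lemma~\ref{lem:good}, the good points of $\cX(\Q_p)$ have volume
\begin{equation}\label{eq:beta}
\beta_p=(1+n_p/p)(1-p^{-2})\,\zeta_{F,p}(1)^{-1}=1+O(p^{-2}).
\end{equation}

\section{Upper bounds}\label{s:upper}

\subsection{Counting isotropic vectors}

Let $A$ be an integral symmetric $2\times2$ matrix with $\det A\ne0$, and let $k=v_p(\det A)$. If $A$ has rank one modulo $p>3$, let $\chi_p(A)$ be the Legendre symbol of minus a nonzero value of $A$. Put $w(A)=\prod w_p$, where
\[
w_p=1\ \ (k=0),\qquad w_p=1+\chi_p(A)\ \ (k=1,\ p>3),\qquad w_p=\kappa(k+1)^2\ \ \text{(otherwise)}.
\]
The number of representations of a binary form by three squares is a product of explicit local factors \cite{Pall}. These give
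\begin{equation}\label{eq:Pall}
\tau(\cont A)\cdot\#\{v\in\Lambda:A(v)=A\}\ll s^{1+\varepsilon}\,w(A/s^2),
\end{equation}
where $s^2$ is the largest square dividing $\cont A$.

Write $Q_A$ for the form \eqref{eq:Q} attached to $A$. Fix $\lambda\approx U$ and $m\in\Z$. The $A$ with $Q_A(\lambda)=m^2$ form an affine lattice of rank $2$, or the empty set. Its basis vectors have size $\asymp U$, because a form vanishing at $\lambda$ is $[\lambda,\cdot]$ times a linear form. So the $A$ of size $O(V^2)$ lie in a square of side $O(R)$ in this lattice, where $R=V^2/U$.

\begin{lemma}\label{lem:Shiu}
Let $V\ge U^{0.55}$ and $q\le R^{1/2}$. The sum of $w(A)$ over those of these $A$ that have $\det A\ne0$ and lie in a given class of the affine lattice modulo $q$ is
\[
\ll q^\varepsilon(R/q)^2\prod_{p\mid m\Nm(\lambda),\ p\le R}(1+\kappa/p).
\]
\end{lemma}

\begin{proof}
On the class, $\det A$ is a quadratic polynomial in two variables whose content divides a bounded multiple of $q^2$. Let $D$ be its primitive part. At the cost of a factor $q^\varepsilon$, we may replace $w_p$ by $\kappa(v_p(D)+1)^2$ when $p\mid 6q$ and $p\mid D$, and by $1$ when $p\mid 6q$ and $p\nmid D$. The density of $p^k\mid D$ is $\ll\min(p^{-1},(k+1)^\kappa p^{-k/2})$.

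Let $p\nmid6qm\Nm(\lambda)$. Then the diagonal entries $\alpha,\beta$ of the Gram matrix of $\lambda v$ are coordinates modulo $p$. The curve $D=0$ is the smooth conic $\alpha\beta=m^4$, and $\chi_p=(-\alpha/p)$ sums to zero on it. So $w_p$ has mean $1+O(p^{-2})$.

Put $y=R^{1/20}$. For each $A$, let $s\ge1$ be the least integer for which the $y^{1/s}$-smooth part $d$ of $D$ is at most $y$. Since $|D|\le R^\kappa$, the larger primes contribute a factor $\ll\min(\kappa^s,R^\varepsilon)$ to $w$. If $s\ge2$, there is a product $d'$ of primes in $(y^{1/s},y^{1/(s-1)}]$ with $dd'\mid D$ and $y<dd'\le y^2$. If $s=1$, put $d'=1$.

Fix $d$, $d'$ and a class modulo $d^2d'$, and apply an upper bound sieve to the primes $p\le y^{1/s}$ not dividing $d$. For $s=1$, summing over $d$ and the classes gives the stated bound. For $s\ge2$, first insert the factor $(dd'/y)^\vartheta\ge1$, where $\vartheta=\min(C(s-1)/\log y,\,1/10)$. Every prime involved has $p^\vartheta\le e^C$, so by Mertens' estimate the Euler product changes by $O_C(1)$, apart from the value of $\kappa$. We gain the factor $y^{-\vartheta}=\max(e^{-C(s-1)},y^{-1/10})$. For large $C$, the sum over the $O(\log y)$ values of $s$ is bounded.
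\end{proof}

\begin{corollary}\label{cor:triples}
The sum of $\tau(\cont A(v))$ over the triples $(v,\lambda,m)$ with $0<|v|\le V$, $\lambda\approx U$ and $Q_v(\lambda)=m^2$ is $\ll UV^5+U^{5/2}V^{7/2}$.
\end{corollary}

\begin{proof}
A form $Q$ with $\disc Q\ne0$ takes square values at $\ll U(UV)^\varepsilon$ points $\lambda$: fix one coordinate and use the divisor bound. The $O(V^3)$ vectors with $\det A(v)=0$ have $\disc Q_v\ne0$, so their contribution is acceptable.

For the rest, by \eqref{eq:Pall} and summation over $s$, it suffices to bound the sum of $w(A)$ over $(A,\lambda,m)$. For $V\ge U^{0.55}$, sum Lemma~\ref{lem:Shiu} over $\lambda$ and $m\ll UV$. For smaller $V$, there are $O(V^6)$ matrices, of which $O(V^{2+\varepsilon})$ have $\disc Q_A=0$. The sum is then $\ll U^{\varepsilon}(V^6U+V^2U^2)\ll U^{5/2}V^{7/2}$.
\end{proof}

\begin{proposition}\label{prop:vectors}
Let $r>0$ and $Y\ge1$. The number of $(\lambda,\fL,x)$ with $\lambda\approx U$, $\fL\in\fJ_\lambda$, $x\in\fL$ primitive and isotropic, $\Ht_\fL(x)\le r$ and $c(x)\ge Y$ is
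\[
\ll U^6(r^5+r^{7/2})Y^{-1/2}.
\]
\end{proposition}

\begin{proof}
Write $c(x)=dd'$ with $d=\gcd(c(x),N)$. Then $d'\mid d$. We have $x/c(x)=(\lambda_0v,m)$, where $\lambda_0\mid\lambda$ has norm $N/d$ and $|v|\ll(r/d')|\lambda_0|$. By Lemma~\ref{lem:mult}, the vector $x$ is primitive in $\ll d^{1+\varepsilon}d'\gcd(d,\cont A(v))$ lattices.

Given $\lambda_0$ and $d$, there are $O(d^\varepsilon)$ choices of $\lambda$ and $d'$. Also $\sum_{d\approx D}\gcd(d,n)\ll D\tau(n)$. By Corollary~\ref{cor:triples}, the range $d\approx D$, $d'\approx D'$ contributes
\[
\ll D^{2+\varepsilon}D'\,(U^2/D)^3\,(r^5+r^{7/2})\,D'^{-7/2}.
\]
Now sum over dyadic $D,D'$ with $DD'\gg Y$.
\end{proof}

\subsection{Counting planes}

Let $B\ge1$, and let $Z$ exceed a large constant. A null plane with $\Ht_\fL\le B$ is \emph{$Z$-regular} if each of its primitive vectors with $\Ht_\fL(x)\le Z^2B^{1/2}$ satisfies $\Ht_\fL(x)\ge B^{1/2}/Z$ and $c(x)\le Z^{27}$. This then applies to both vectors of a reduced basis.

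\begin{corollary}\label{cor:planes}
Let $n(\fL,B)$ be the number of null planes with $\Ht_\fL\le B$. Sum over $\lambda\approx U$ and $\fL\in\fJ_\lambda$.
\begin{enumerate}
\item We have $\sum n(\fL,B)\ll U^6B^3$. The planes that are not $Z$-regular contribute $\ll U^6B^3Z^{-1/2}$.
\item We have $\sum n(\fL,B)^{1.1}\ll_BU^6$.
\end{enumerate}
\end{corollary}

\begin{proof}
Each plane contains a vector of height $\ll B^{1/2}$. As $\Ht_\fL(\V_x)\asymp\Ht_\fL(x)^2$, a vector of height $r$ lies in $\ll1+B^2/r^3$ of the planes. Summing Proposition~\ref{prop:vectors} over dyadic $r$ gives (1).

Let $\eta$ be the first minimum of $N^{-1}\fL$. This lattice is self-dual up to a bounded index, so its fourth minimum is $\asymp1$ and its very short vectors are isotropic. It has $\ll_B(r/\eta)^3$ vectors of length at most $r\ll B^{1/2}$. Hence $n(\fL,B)\ll_B\eta^{-3-\varepsilon}$. For small $r$, Proposition~\ref{prop:vectors} shows that $O(U^6r^{7/2})$ lattices have $\eta\le r$. This gives (2).
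\end{proof}

We also need to count the planes through one vector. Let $v\in\Lambda$ be primitive, and let $x=(\lambda v,m)$ be isotropic of content $c$. The planes $\Pi\ni v$ with $x\in\lambda\Pi$ correspond to the primitive vectors $\pm y$ of the rank $2$ lattice $K=\ker(J_\lambda+m)\subset v^\perp/v$.

The lattice $\V_x\cap\V_\Z$ has covolume $\asymp|x/c|^2$. Its intersection with $\lambda\Lambda\oplus\Z$ has index $\gg|\lambda|^2$, again because $E$ has no isotropic $3$-space. So $K$ has covolume $\gg|\lambda||v|/c^2$. Suppose that $x$ satisfies the three bounds in the definition of $Z$-regularity. Consider the disc of those $y$ with $\Ht(\Pi)\ll B|\lambda|^2$, and a symmetric convex subset of relative area $\vartheta$. In that subset, a sublattice of $K$ of index $n$ has
\begin{equation}\label{eq:fibre}
\ll1+Z^\kappa B^{1/2}\vartheta/n
\end{equation}
primitive vectors.

Fix a compact set $\cC\subset\cX(\Q_2\times\Q_3)$, on which implied constants may depend. Call $\tL\in\cX(\Q)$ \emph{admissible} if it is surjective, lies in $\cC$, and is good at all $p>3$. Such an $\tL$ is a primitive vector times one of finitely many scalars. In upper bounds we may therefore take $\tL$ and $\tP$ primitive, and write $u=g\lambda$ with $g\in\Z_{>0}$.

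\begin{proposition}\label{prop:small}
Let $r>0$ and $G\ge1+r^6$. The number of pairs $\Pi\subset L$ with $\tL$ admissible, $\Ht(L)\approx T$, $\Ht(\Pi)\le rT^{2/3}$ and $|\lambda|\le r^2T^{1/3}/G$ is $\ll r^3T^2G^{-\theta}$.
\end{proposition}

\begin{proof}
By dyadic summation we may assume that $G$ is large and $|\lambda|\asymp U=r^2T^{1/3}/G$. Then $g\ll G$. By \eqref{eq:height}, we are counting null planes of height at most $B\asymp G^2/r^3\ge G^{3/2}$, and $U^6B^3\asymp r^3T^2$. Let $Z$ be a small power of $G$. By Corollary~\ref{cor:planes} we need only count $Z$-regular planes.

Let $v$ be either vector of a reduced basis of $\Pi$. It gives a triple $(v,\lambda,m)$ with $|v|\ll V=Z^2B^{1/2}U$. There are $\ll UV^5$ such triples. Fix one, and choose $\mu\in\cO$ with $[\lambda,\mu]=1$. By \eqref{eq:quad}, the quadratic map
\[
f(y)=v\wedge y\wedge J_\mu y\qquad(y\in K)
\]
takes the value $\pm g\tL$ at our plane.

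By Lemma~\ref{lem:scalar}, $f$ is nonzero modulo each $p>3$ with $p\nmid A(v)$. By the same lemma and compactness, its content at $2$ and $3$ is bounded, and its supremum on the disc is $\asymp GT$. Here we use that $Q_v\neq0$ for nonzero $v\in L$ over every completion of $\Q$, and that $f$ depends only on $\mu$ modulo $\lambda$.

\emph{Case 1: $g\le G^{1/2}$.} Then $|f(y)|$ is $\ll G^{-1/2}$ times the supremum. Factor a largest coordinate of $f$ over $\mathbb C$. This confines $y$ to two convex sets of relative area $\ll G^{-1/4}$. By \eqref{eq:fibre}, the total is $\ll UV^5(1+Z^\kappa B^{1/2}G^{-1/4})$.

\emph{Case 2: $g>G^{1/2}$.} Let $g'$ be obtained from $g$ by removing the primes $p>3$ that divide $A(v)$. By Lemma~\ref{lem:local}(1), one of the two basis vectors has $g'\ge g^{1/2}$. We use that one. Factor a primitive coordinate of $f$ over $\overline\Q_p$ for each $p\mid g'$. This shows that the $y$ with $g'\mid f(y)$ lie in $O(G^\varepsilon)$ sublattices of index $\gg g'^{1/2}\ge G^{1/8}$.

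We also have $g'\mid\disc Q_v\ne0$. We claim that there are $\ll G^\varepsilon UV^5$ quadruples $(v,\lambda,m,g')$. If $G\ge R^{1/4}$, this is the divisor bound. Otherwise write $\disc Q_v=\beta^2-4m^2\gamma$ in the basis $\lambda,\mu$. For fixed $(\lambda,m)$, the condition $g'\mid\disc Q_v$ has density $\ll\gcd(m,g')/g'$. The number $s$ in \eqref{eq:Pall} is bounded, by Lemma~\ref{lem:local}(1). So the claim follows on summing Lemma~\ref{lem:Shiu} over $m$, $\lambda$ and $g'\ll G$.

By \eqref{eq:fibre}, the total in this case is $\ll G^\varepsilon UV^5(1+Z^\kappa B^{1/2}G^{-1/8})$. Both totals are $\ll Z^\kappa G^{-1/9}U^6B^3$.
\end{proof}

We always have $|\lambda|\ll r^2T^{1/3}$, and Corollary~\ref{cor:planes} covers bounded $G$. So for $r\ll1$,
\begin{equation}\label{eq:short}
\#\{\Pi\subset L:\ \tL\text{ admissible},\ \Ht(L)\approx T,\ \Ht(\Pi)\le rT^{2/3}\}\ll r^3T^2 .
\end{equation}
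By Minkowski's theorem, there are in particular $O(T^2)$ admissible $\tL$ of height at most $T$.

\subsection{Points that are not good}

A prime dividing the conductor gives rise to integral points that are not good, with relative weight about $1/p$. So we must show that the admissible points do not concentrate on conductors with very many prime factors.

\begin{lemma}\label{lem:rich}
For each $C$, the sum of $\prod_{p\mid\Nm\pi}(1+Cp^{-0.97})$ over the admissible $\tL$ with $\Ht(L)\approx T$ is $O_C(T^2)$.
\end{lemma}

\begin{proof}
Call a power of two $P$ \emph{rich} for $L$ if at least $P^{0.96}$ primes $\fp$ of norm $\approx P$ divide $\pi$. If $P$ is the largest rich value, the product is $\ll\exp(O(P^{0.03}))$. So it suffices to show that a given large $P$ is rich for $\ll T^2\exp(-P^{1/4})$ points. We may assume $P\ll(\log T)^{1.1}$.

Divide the split primes of norm $\approx P$ into $O(P^{1/2})$ blocks of size at most $P^{1/2}$. In some block, at least $k\asymp P^{0.46}$ primes divide $\pi$. Fix that block.

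Put $\eta=\exp(-P^{1/4})$. By \eqref{eq:short}, after discarding $O(\eta^3T^2)$ points, the last minimum of $L\cap\Lambda$ is $\ll T^{1/3}/\eta$. The primitive vectors of length at most $T^{1/3}/\eta^2$ then equidistribute modulo each prime of the block. By Lemma~\ref{lem:local}(3), one of them satisfies
\begin{equation}\label{eq:bias}
\sum_{\fp\text{ in the block}}\chi_\fp(v)\ge k/2 .
\end{equation}
By Minkowski's theorem, this $v$ lies in a plane $\Pi\subset L$ with $\Ht(\Pi)\le rT^{2/3}$, where $r\asymp1/\eta$.

Put $G=\exp(P^{1/3})$. By Proposition~\ref{prop:small}, we may assume $|\lambda|\ge r^2T^{1/3}/G$. By Corollary~\ref{cor:planes} with $B=G^2$ and $Z=G^{20}$, we may assume that the plane is $Z$-regular. By \eqref{eq:fibre}, each triple $(v,\lambda,m)$ then accounts for at most $G^\kappa$ points $\tL$.

The $\lambda$ whose norm is divisible by $k/4$ primes of the block have density $\ll e^{-k}$. For the other $\lambda$, fix $m$. By \eqref{eq:Q}, $v\cdot v$ is uniformly distributed on the affine lattice modulo the primes of the block that do not divide $\Nm(\lambda)$. Their product is $T^{o(1)}$. By Hoeffding's inequality, \eqref{eq:bias} has density $\ll\exp(-P^{0.41})$. So Lemma~\ref{lem:Shiu} leaves $\ll G^\kappa T^2\exp(-P^{2/5})$ triples, provided that its factor $q^\varepsilon$ is harmless.

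To check this, split the block further into sets of at most $P^{1/2}$ primes only once, as above, and apply the proof of Lemma~\ref{lem:Shiu} keeping the true weights $w_p$ at the primes of $q$. Their product has second moment $\prod_{p\mid q}(1+O(1/p))=O(1)$. By the Cauchy--Schwarz inequality, its mean on the classes satisfying \eqref{eq:bias} is $\ll\exp(-P^{0.41}/2)$, as required.
\end{proof}

Let $\tL\in\cX(\Q)$ be integral at all $p>3$. Let $\chi:G_\Q\to\Gamma$ be its cubic character, and let $f$ be the product of the primes $p>3$ ramified in $\chi$. The prime-to-$6$ part of $\Nm\pi$ is $fn$ for an integer $n$, which we call the \emph{excess}. The point is good at $p>3$ if and only if $p\nmid n$.

\begin{proposition}\label{prop:excess}
The number of such $\tL\in\cC$ with $|\pi|\le T$ and excess at least $Y\geq1$ is $\ll T^2Y^{-0.01}$.
\end{proposition}

\begin{proof}
The homomorphisms to $A_4$ above $\chi$ are described by $H^1(\Q,V_4(\chi))$. Let $t(\chi)$ be the order of the subgroup of classes that are trivial at $2,3,\infty$ and unramified elsewhere. The group $\SO_3\times\bR$ satisfies the Hasse principle and has class number one. So by Lemma~\ref{lem:good}, for $\chi\ne1$ the nonzero classes give admissible points with $\Nm\pi\asymp f$, for one fixed compact set. Each point arises at most three times. By Lemma~\ref{lem:rich},
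\begin{equation}\label{eq:t}
\sum_{\chi:\,f\le X}t(\chi)\prod_{p\mid f}(1+Cp^{-0.97})\ll_CX .
\end{equation}

A point of excess $n$ has a class that is unramified outside $6n$. There are $\ll t(\chi)\prod_{p\mid n}4$ such classes. For each of them, Lemmas~\ref{lem:good} and~\ref{lem:bad} bound the number of points by a product of local factors. The result is $\ll t(\chi)b_f(n)$, where $b_f$ is multiplicative and
\[
\sum_{i\ge1}b_f(p^i)p^{-0.99i}\ll\begin{cases}p^{-0.97}&p\mid f,\\ p^{-1.9}&p\nmid f.\end{cases}
\]
Hence $\sum_{n\approx Y}b_f(n)\ll Y^{0.99}\prod_{p\mid f}(1+Cp^{-0.97})$. Apply \eqref{eq:t} with $X\asymp T^2/Y$, and sum over dyadic ranges.
\end{proof}

\section{The moments}\label{s:asymp}

In this section $S$ also contains $\infty$. Let $K_S=\bS(\R)\times\prod_{p\in S}\bS(\Z_p)$, with the integral structure of the Hurwitz order. All test functions are continuous, compactly supported, nonnegative and $K_S$-invariant. For a test function $\psi$ on $\cM(\Q_S)$, let $\psi_T$ be obtained by replacing $(\tL,\tP)$ with $(T^{-1}\tL,T^{-2/3}\tP)$ at the real place.

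\subsection{Equidistribution}

Write $N^{-1}\fL=g^{-1}\V_\Z$ with $g\in G_2(\A_f)$. Let $\mu_\fL$ be the invariant probability measure on the orbit $g\,\bS(\A)$ in $G_2(\A)/G_2(\Q)$.

\begin{lemma}\label{lem:GO}
As $N\to\infty$, the measures $\mu_\fL$ converge to the Haar probability measure.
\end{lemma}

\begin{proof}
The centralizer of $\SO_3$ in $G_2$ is finite. In this situation \cite[Theorem 1.7]{GO} says the following. The measures on the orbits $g_i\bS(\A)$ are tight. For a convergent sequence, there are a connected semisimple $\Q$-subgroup $\mathbf M$, and elements $\gamma_i\in G_2(\Q)$ and $h_i\in\bS(\A)$, such that $\SO_3\subset\gamma_i\mathbf M\gamma_i^{-1}$ and $g_ih_i\gamma_i$ converges. If $\mathbf M=G_2$, the limit is Haar measure.

Suppose that $\mathbf M\ne G_2$. Then $\mathbf M$ is conjugate to $\SO_3$, or has type $A_2$ or $A_1\times A_1$. In the first two cases it fixes a rational line. In the last it preserves a rational $3$-space that is closed under the octonion commutator. Translating by $\gamma_i$ gives an $\SO_3$-invariant subspace of the same kind whose height $\Ht_{\fL_i}$ is bounded.

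The only such subspaces are $\{(0,0,m)\}$ and $\{(a,-a,0)\}$. Modulo each $p\mid N$, both meet $\Pi_0$ trivially, and neither is orthogonal to $\Pi_0$. So both have height $\gg N$, a contradiction.
\end{proof}

Let $S$ consist of $\infty$ and the primes up to a large $z$. By Lemma~\ref{lem:form}, regard $\psi_T$ as a function of $(u,y)\in(\bR\times\cY)(\Q_S)$. Put
\[
\Theta_\psi(T)=\sum_u\ \sum_{\fL}\ \sum_y\psi_T(u,y).
\]
Here $u\in\cO[1/S]$ is primitive outside $S$, the lattice $\fL$ runs over $\prod_{p\notin S}\fJ_{u,p}$, and $y\in\cY(\Q)$ is primitive in $\bigwedge^2\fL$ outside $S$.

\begin{proposition}\label{prop:Theta}
The limit of $T^{-2}\Theta_\psi(T)$ exists and equals $(1+O(1/z))\int\psi$, with an absolute implied constant.
\end{proposition}

\begin{proof}
Let $N'$ be the prime-to-$S$ part of $\Nm(u)$, so that $N'\asymp_\psi T^{2/3}$. The inner sum has the form $\sum_yf(gy)$, where $f$ lies in a compact family of continuous compactly supported functions on $\cY(\A)$. The Hurwitz order has class number one, and $\fJ_{u,p}$ is stable under $\bS(\Z_p)$. So the sum over $\fL$ does not change if each inner sum is replaced by its mean under $\mu_\fL$.

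Corollary~\ref{cor:planes}(2) gives uniform integrability on average over $u$ and $\fL$. By Lemma~\ref{lem:GO}, we may then replace $\mu_\fL$ by Haar measure, with a total error $o(T^2)$. Both $G_2$ and the stabilizer of a point of $\cY$ have Tamagawa number one. So the Haar mean is $\int_{\cY(\A)}f$, by the mean value formula of Siegel and Weil \cite{Weil}.

The primitive vectors of $\bigwedge^2\fL$ have volume $N'^{-6}\prod_{p\notin S}(1-p^{-6})$. By \eqref{eq:J} and $|\Nm u|_S=N'$, the contribution of $u$ is
\[
\prod_{p\notin S}(1-p^{-6})\prod_{p\mid N'}\Big(1+\frac1p\Big)\int_{\cY(\Q_S)}\psi_T(u,y)\,|\Nm u|_S^{-4}\,|\omega_\cY| .
\]
The sum over $u$ is asymptotic to the corresponding integral times $\prod_{p\notin S}(1+O(p^{-2}))$. Now apply Lemma~\ref{lem:form}. Its constant is an $S$-unit for large $z$, so it does not affect the measure.
\end{proof}

\subsection{Counting Lagrangian lattices}

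\begin{proposition}\label{prop:pairs}
Let $S$ and $z$ be as above. Suppose that $\psi$ is supported on pairs with $\tL$ good and $\tP$ primitive at each $3<p\le z$. Let $P_\psi(T)$ be the sum of $\psi_T(\tL,\tP)$ over the rational pairs with $\tL$ surjective, $\tL$ good outside $S$, and $\tP$ primitive outside $S$. Then every limit point of $T^{-2}P_\psi(T)$ is $(1+O(1/z))\int\psi$, with an absolute implied constant.
\end{proposition}

\begin{proof}
Take $z'>z$, with corresponding set $S'$. Other implied constants may depend on $\psi$, but not on $z'$.

\emph{Upper bound.} By Proposition~\ref{prop:small}, the pairs with $g>z'$ contribute $O(T^2z'^{-\theta})$. By Corollary~\ref{cor:planes}(2), once $k$ is large in terms of $z'$, the same holds for the remaining pairs with $p^k\mid\Nm(u)$ for some $p\le z'$.

Let $\psi'$ be $\psi$ times the indicator functions, for $z<p\le z'$, of the conditions that $\tL$ is good, $\tP$ is primitive and $p^k\nmid\Nm(u)$. By the discussion before \eqref{eq:height}, all pairs that are left are counted in $\Theta_{\psi'}(T)$. By \eqref{eq:beta}, $\int\psi'\le(1+O(1/z))\int\psi$. Let $z'\to\infty$.

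\emph{Lower bound.} Define $\psi'$ in the same way with $k=2$. Require in addition that, at some $z<p\le z'$, the local homomorphism to $A_4$ is unramified with image of order $2$. For large $z'$ we have $\int\psi'\ge(1-O(1/z))\int\psi$. For large $T$, a point in the support that is good outside $S'$ has $\chi\ne1$, and so is surjective. We must show that the other terms of $\Theta_{\psi'}(T)$, and the repeated terms, are negligible.

The terms are null planes of height $O(1)$ in lattices of $\fJ_\lambda$, with $|\lambda|\asymp T^{1/3}$. Discard those that are not $Z$-regular, at a cost $O(T^2Z^{-1/2})$, and take $z'>Z^{27}$. Each remaining plane contains a vector that is primitive in $\V_\Z$ outside $S'$. By Lemma~\ref{lem:mult}(1), it occurs for only one $\fL$, and $\tP$ is primitive outside $S'$. Since $u$ is primitive there, \eqref{eq:u} shows that $\tL$ is integral there.

Write $\tL=g\tL_1$, with $g$ prime to $S'$ and $\tL_1$ primitive outside $S'$. Then $g\mid u(\tL_1,\tP)$. Fix $\tL_1$ and $g\approx G$. Rescale $L\cap\Lambda$ to have covolume one. Then our planes have covolume $\asymp G^{2/3}$, and both their minima are $\asymp_ZG^{1/3}$.

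Let $g'\mid g$, and let $\Pi,\Pi'$ be two of these planes that are congruent modulo $g'$. Then $\tP\wedge\tP'$ is $g'$ times a vector of $\Pi$ of length $\ll G^{4/3}/g'$. That vector determines $\Pi'$ up to $O(1)$ choices. Hence
\begin{equation}\label{eq:class}
\text{each class modulo $g'$ contains $O_Z\big((G/g')^2\big)$ of our planes.}
\end{equation}

If $g=1$ and $\tL$ is not good, its excess is greater than $z'$. By \eqref{eq:class} and Proposition~\ref{prop:excess}, these terms contribute $O_Z(T^2z'^{-0.01})$.

If $g>1$, then $g>z'$. There are $O(T^2/G^2)$ choices of $\tL_1$. Those with excess $n\ge G^{\theta}$ contribute $O_Z(T^2G^{-\theta/100})$ in total over $g\approx G$, by \eqref{eq:class} with $g'=1$.

For the others, take $g'=g/\gcd(g,n^\kappa)$. We claim that the solutions of $g\mid u$ lie in $O(G^\varepsilon)$ classes modulo $g'$. At $p\nmid n$ this is Lemma~\ref{lem:local}(2). At $p\mid n$, note that the two conics $u=0$ meet transversally wherever $\Nm\pi$ is invertible. By the Nullstellensatz, their equations and Jacobian minors generate a fixed power of $\Nm\pi$, and Hensel's lemma gives the claim. So these $\tL_1$ contribute $O_Z(T^2G^{-2}\cdot G^{1+\varepsilon}G^{2\kappa\theta})$, which saves a power of $G$ when $\theta$ is small.

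Sum over dyadic $G\gg z'$. Then let $T\to\infty$, $z'\to\infty$ and $Z\to\infty$, in this order.
\end{proof}

\begin{theorem}\label{thm:Lag}
Let $S\supset\{2,3,\infty\}$ be finite. Let $\phi$ be a test function on $\cX(\Q_S)$, supported on points that are good at each $p>3$ in $S$. Define $\phi_T$ by replacing $\tL$ with $T^{-1}\tL$ at the real place. Then the sum of $\phi_T(\tL)$ over the surjective $\tL$ that are good outside $S$ is
\[
T^2\int\phi\,|\omega_\cX|\prod_{p\notin S}\beta_p+o(T^2).
\]
\end{theorem}

\begin{proof}
We may enlarge $S$ to contain exactly the primes up to a large $z$. Choose $\psi$ as in Proposition~\ref{prop:pairs} whose integral over $\tP$ is $\phi$. Let $\psi^C$ be its dilation by a large factor $C$ in the real variable $\tP$.

Suppose that $L$ has no plane of height below $\eta T^{2/3}$. By counting lattice points in $\bigwedge^2L$, its contribution to $P_{\psi^C}(T)$ is
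\[
C^3\Big(\phi_T(\tL)\prod_{p\notin S}(1-p^{-3})+o(1)\Big)\qquad\text{as }C\to\infty,
\]
uniformly in $L$ and $T$.

By \eqref{eq:short}, there are $O(\eta^3T^2)$ other points. A rank $3$ lattice of covolume one has $\ll C^3+C^2n_0$ primitive vectors of length at most $C$, where $n_0$ is the number of those of length $O(1)$. So by \eqref{eq:short} again, these points contribute $O((\eta^3C^3+C^2)T^2)$.

Divide by $C^3T^2$ and apply Proposition~\ref{prop:pairs}. Then let $C\to\infty$, $\eta\to0$ and $z\to\infty$, in this order.
\end{proof}

\subsection{Proofs of the main theorems}\label{ss:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
We may assume that each $\Sigma_p$ is one conjugacy class. With the trivial class at $\infty$, these classes define an orbit in $\cX(\Q_S)$. Its stabilizer has order $1/\mathfrak m$, where $\mathfrak m=\frac1{24}\prod_p(\#\Sigma_p/24)$.

Choose a test function $\phi$ on this orbit, as in Theorem~\ref{thm:Lag}, supported where $1\le|\Nm\pi|_S\le1+\varepsilon$. Normalize it by $\int_{\bG(\Q_S)}\phi(g\tL)\,dg=1$. Then $\int\phi\,|\omega_\cX|=(1+O(\varepsilon))\mathfrak m$. Let $\Phi$ be $\phi$ times the indicator function of the good points outside $S$, and put
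\[
\Psi(g)=\sum_{\tL\text{ surjective}}\Phi(g\tL),\qquad g=(q,t)\in\bG(\A)/\bG(\Q).
\]
Both $F$ and the Hurwitz order have class number one. So $g$ is represented by a positive real scalar times an element of a compact group that normalizes $K_S$ and preserves goodness. Theorem~\ref{thm:Lag} and equicontinuity give
\[
\Psi(g)\sim|\Nm t|_\A^{-1}\int\phi\,|\omega_\cX|\prod_{p\notin S}\beta_p ,
\]
uniformly as $|\Nm t|_\A\to0$.

Integrate over $X/2\le|\Nm t|_\A^{-1}\le X$ with respect to Tamagawa measure. The Tamagawa number of $\bG$ is one, so the result is asymptotic to $(1+O(\varepsilon))\,\mathfrak m\,(X/2)\prod_{p\notin S}\beta_p$.

Now unfold the same integral. If $\Phi(g\tL)\ne0$, the product formula gives $|\Nm t|_\A^{-1}=(1+O(\varepsilon))f$, where $f$ is the product of the ramified primes outside $S$. A conjugacy class of surjections has $12$ elements and a stabilizer of order $2$. So by Lemma~\ref{lem:good}, each $\rho$ with $f$ in the range contributes
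\[
\tfrac1{24}\,\varrho_S^{-1}\prod_{p\notin S}(1-p^{-2}),
\]
where $\varrho_S$ is the residue of $\prod_{p\notin S}\zeta_{F,p}(s)$ at $s=1$. Near the two ends of the range the contribution lies between zero and this value.

By \eqref{eq:beta}, $\varrho_S\prod_{p\notin S}\beta_p/(1-p^{-2})=c_S$. Letting $\varepsilon\to0$, we find that the number of $\rho$ with $X/2<f\le X$ is asymptotic to $24\,\mathfrak m\,c_SX/2$. Summing over dyadic ranges finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:Q8} and~\ref{thm:omega}]
The elements of $E(X)$ are nontrivial characters $\chi:G_\Q\to\Gamma$. Take $S=\{2,3\}$, and fix the restrictions $\chi_2$ and $\chi_3$ of $\chi$ at these primes. The number of such $\chi$ with $f\le X$ is asymptotic to $c_SX/9$ (see \cite{Wood10}). The product of all ramified primes is $f$ or $3f$, according to $\chi_3$.

Each $\chi_p$ has exactly $8$ lifts to $\tA$ with inertia of odd order. If $\chi_p$ is unramified, they are given by the lifts of Frobenius. If it is ramified, they are given by one of the four subgroups of order $3$ and an unramified character with values in $\pm1$. So Theorem~\ref{thm:count} gives $c_SX/9+o(X)$ totally real surjections with odd inertia above these $\chi$.

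By the Schur--Zassenhaus theorem, the number of such surjections above a given $\chi$ is $[Q_8:Q_8^\Gamma]\cdot\#\Sur_\Gamma(\Gs(K),Q_8)$. This proves Theorem~\ref{thm:Q8}.

Now let $\bar\rho:G_\Q\to A_4$ be a totally real surjection with odd inertia. It lifts locally with odd inertia at every place. By the Hasse principle for the Brauer group, it lifts globally. Exactly one quadratic twist of a global lift has odd inertia at all primes, so $\omega$ is well defined.

The $\bar\rho$ with $\omega=1$ correspond to the surjections just counted. For $\omega=-1$, twist the lift by the character of $\Q(i)$. This makes it totally real, and it replaces $\Sigma_2$ by another set of $8$ elements. Theorem~\ref{thm:count} therefore gives the same asymptotic. Dividing by $[V_4:V_4^\Gamma]=4$ proves Theorem~\ref{thm:omega}.
\end{proof}

\end{document}
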